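\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{{\rm i}}
\newcommand{\sh}{\mathfrak s}
\newcommand{\Proof}{\noindent{\em Proof.} }
\newcommand{\QED}{\hfill$\square$\par\medskip}

\title{On the Instability and Bifurcation of Pulsatile Flow of a Viscous Liquid in a Circular Pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the laminar (Womersley) flow driven through a circular pipe by a time-periodic flow rate can be exponentially unstable. The mean flow rate and the period may be prescribed at will, and the oscillating part of the flow rate may be taken arbitrarily small in $L^1$. We deduce that non-parallel solutions of the Navier--Stokes equations, time-periodic in a uniformly translating frame, bifurcate from Womersley flow. The space $L^1$ is borderline: every Womersley flow whose flow rate is small in $L\log L$ is linearly stable. The proof does not track eigenvalues of frozen velocity profiles. It shows instead that a short pulse acts on disturbances as a very large operator of rank one.
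\end{abstract}

\section{Introduction}
When a viscous liquid is pumped through a long circular pipe at a rate that varies periodically in time, as blood is in an artery, it may move in straight lines parallel to the axis. This motion was computed by Sexl \cite{Se} and Womersley \cite{Wo}. Experiments show that pulsation can destroy it at mean Reynolds numbers at which steady flow is still laminar; see, e.g., \cite{Xu}. Our aim is to prove that pulsation can indeed make the laminar motion unstable to infinitesimal disturbances, and to find out how little of it is needed.

Let $\Sigma$ be the unit disk. If the radius and the viscous time are taken as units, velocity $U$ and pressure $p$ obey
\begin{equation}\label{NS}
\begin{gathered}
\partial_tU+U\cdot\nabla U=\Delta U-\nabla p,\qquad {\rm div}\,U=0\qquad\text{in }\Sigma\times\R,\\
U=0\ \text{ on }\partial\Sigma\times\R,\qquad \int_\Sigma U\cdot e_z=g(t),
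\end{gathered}
\end{equation}
where the flow rate $g$ is smooth and $T$-periodic. Problem \eqref{NS} has exactly one $T$-periodic solution of the form $V_g(r,t)\,e_z$, the {\em Womersley flow} \cite{BdV,GR}. For a constant flow rate $\Phi$ it is the Hagen--Poiseuille flow $V_\Phi=2\Phi(1-r^2)/\pi$. Small disturbances of $V=V_g$ satisfy
\begin{equation}\label{LNS}
\partial_tv+V\partial_zv+v_r\,\partial_rV\,e_z=\Delta v-\nabla q,\qquad {\rm div}\,v=0,\qquad v|_{r=1}=0 ,
\end{equation}
and carry no flux. We call $\mu$ a {\em Floquet multiplier} if \eqref{LNS} has a nonzero solution, periodic in $z$, with $v(t+T)=\mu v(t)$. The question, which is classical \cite{Da}, is whether $|\mu|>1$ can occur.

What is known about it is, essentially, numerical. Yang \& Yih \cite{YY} found only decaying modes. Growing ones were later computed, for sinusoidal driving of large amplitude, by Blennerhassett \& Bassom \cite{BB} and Thomas {\em et al.} \cite{TBBD}. We are not aware of a proof of instability for any flow rate. One reason is that in a circular pipe there is no steady instability to start from. Hagen--Poiseuille flow is linearly stable at large Reynolds number \cite{CWZ}, and a proof of its spectral stability at all Reynolds numbers is given in the recent preprint \cite{All}. Another reason is that the available theorems on time-dependent shear flows, such as \cite{Gr,LZ}, concern a frozen profile or a limited interval of time. A disturbance that grows during one part of the cycle may well lose all it has gained during the rest.

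We show that the answer is affirmative, in a strong sense. Given any mean flow rate $\Phi$, zero included, any period $T$, and any $\varepsilon>0$, there is a smooth $T$-periodic function $h$ with
\[
\int_0^Th\,dt=0,\qquad \int_0^T|h|\,dt<\varepsilon ,
\]
such that $V_{\Phi+h}$ has a Floquet multiplier as large as we please; see Theorem \ref{T1}. Thus {\em moving an arbitrarily small volume of liquid back and forth once per period destabilizes pipe flow at every mean Reynolds number}. As a consequence, non-parallel solutions of \eqref{NS} branch off the Womersley flows; see Theorem \ref{T2}. The norm of $L^1$ cannot be replaced by that of $L^p$, $p>1$, or even of $L\log L$; see Theorem \ref{T3}. Our $h$ consists of two short pulses with a high peak, and we make no claim about sinusoidal flow rates.

The mechanism is as follows. A pulse of duration $\tau$ displaces the core of the liquid rigidly, and leaves at the wall a thin jet that spreads self-similarly, with thickness $\sqrt t$ and speed proportional to $1/t$. Inside the jet, \eqref{LNS} reduces to the linearized Prandtl equation. We show that the latter has an unstable eigenvalue in similarity variables. Disturbances then grow like a power of $t/\tau$, and so the amplification tends to infinity as $\tau\to0$, {\em while the displaced volume stays fixed}. To turn amplification into instability one must close the cycle. In the limit, a pulse senses the incoming disturbance only through its shear at the wall, and hence acts as an operator of rank one. Two facts then suffice: the wall shear does excite the growing mode, and the growing mode leaves some wall shear for the next pulse.

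The growth in the wall layer is the instability at a critical point of the profile found by Cowley, Hocking \& Tutty \cite{CHT} and G\'erard-Varet \& Dormy \cite{GD}. To obtain a true eigenvalue from it we use the change of unknown of Dietert \& G\'erard-Varet \cite{DG}. Its link with the harmonic oscillator was made explicit by De Anna \& Kortum \cite{DK}. The use of an unstable eigenvalue in similarity variables to produce unbounded amplification is familiar from \cite{JS,ABC}.

Section 2 fixes the notation. Section 3 is devoted to the wall layer: we find the eigenvalue (Lemma \ref{L31}) and a pulse that excites it (Proposition \ref{P31}). In Section 4 we pass to the pipe, establish the rank-one limit (Proposition \ref{P41}) and prove instability. Bifurcation is treated in Section 5, and the complementary stability result in Section 6.

\section{Notation}
We use cylindrical coordinates, and $y:=1-r$ is the distance from the wall. For a function $W$ of $y\in(0,1)$, or of $y\in\R_+$, we put
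\[
\|W\|_*:=\sup\big(|W|+y\,|\partial_yW|\big).
\]
A prime on a function of $r$ denotes $d/dr$, and $*$ between two functions denotes convolution in time.

Until Section 6 all disturbances are axisymmetric and without swirl. Given a wave number $\alpha\ge1$, we identify the field $v(r)e^{\ii\alpha z}$ with $v=(v_r,v_z)$, and set $\|v\|^2=\langle v,v\rangle:=\int_0^1|v|^2r\,dr$. The solenoidal fields tangent to the wall form the Hilbert space
\[
H_\alpha:=\Big\{v:\ \|v\|<\infty,\ \int_0^1v_z\,r\,dr=0,\ v_r=\ii\alpha\,\varphi_v\Big\},\qquad \varphi_v:=\frac1r\int_r^1v_z\,s\,ds,
\]
with orthogonal projection ${\rm P}$. The Stokes operator $\mathscr S$ in $H_\alpha$ is associated with the form
\[
a(v,v):=\int_0^1\big(|v'|^2+r^{-2}|v_r|^2+\alpha^2|v|^2\big)\,r\,dr .
\]
Its domain $\mathcal D_\alpha$ consists of the fields in $H_\alpha$ of class $H^2$ that vanish at $r=1$, and carries the $H^2$-norm. The {\em wall shear}
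\[
\sh(v):=-v_z'(1)
\]
is a bounded functional on $\mathcal D_\alpha$. For a real profile $W(r)$ let
\[
B(W)v:=-\ii\,{\rm P}\big(Wv+W'\varphi_v\,e_z\big).
\]
Then \eqref{LNS} reads $\partial_tv=-\mathscr Sv+\alpha B(V)v$. By Hardy's inequality,
\begin{equation}\label{Hardy}
\|\varphi_v/y\|\le C\|v\|,\qquad \|B(W)\|\le C\|W\|_* .
\end{equation}
The operator $L:=-\mathscr S+\alpha B(V_\Phi)$ generates an analytic semigroup, and $e^{tL}$ is compact from $H_\alpha$ to $\mathcal D_\alpha$ for $t>0$.

On the half-line we work in the complex space $X:=L^2(\R_+)$, with the unitary dilations $(\Lambda_tu)(\eta):=t^{1/4}u(\sqrt t\,\eta)$. The counterpart of $B$ is
\[
b(U)u:=-\ii\Big(Uu-\partial_yU\int_0^yu\Big),\qquad \|b(U)\|\le2\|U\|_* .
\]
We write $b(U)y$ for the result of applying this formula to the function $u=y$.

We shall use backward uniqueness in the following form \cite{Gh}. Let $\mathscr A\ge0$ be self-adjoint, and let $\mathscr B(t)$ be uniformly bounded operators. A solution of $u'+\mathscr Au=\mathscr B(t)u$ that vanishes at the final time vanishes identically.

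The letters $c$ and $C$ stand for positive constants that may change from line to line. They never depend on the duration $\tau$ of the pulse.

\section{Analysis of the Wall-Layer Problem}
The solution of the heat equation on $\R_+$ with boundary value $\delta(t)$ is
\[
k(y,t):=t^{-1}F(y/\sqrt t)\quad(t>0),\qquad F(\eta):=(4\pi)^{-1/2}\,\eta\,e^{-\eta^2/4},
\]
with $k:=0$ for $t\le0$. In this section we study the linearized Prandtl equation
\begin{equation}\label{Pr}
\partial_tu=\partial_y^2u+A\,b(U)u,\qquad u(0,t)=0,
\end{equation}
where $A>0$, and $U$ is either $k$ or a regularization of $k$.

Let $\mathscr P(t,s)$, $t\ge s>0$, be the evolution operator of \eqref{Pr} in $X$ for $U=k$. By scale invariance,
\[
G(R):=\Lambda_{Rt}\,\mathscr P(Rt,t)\,\Lambda_t^{-1},\qquad R\ge1,
\]
does not depend on $t$, and $s\mapsto G(e^s)$ is a strongly continuous semigroup.

\begin{lemma}\label{L31}
If $A$ is large enough, there are $u_*\in X\setminus\{0\}$ and $\sigma\in\mathbb C$ with $\Re\sigma>1$ such that $G(R)u_*=R^\sigma u_*$ for all $R\ge1$.
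\end{lemma}
\Proof Set $\mathscr L:=\partial_t+\ii Ak-\partial_y^2$, so that \eqref{Pr} becomes $\mathscr Lu=\ii A\,\partial_yk\int_0^yu$. Following \cite{DG}, we replace it by the local system
\begin{equation}\label{sys}
\mathscr L\vartheta_1=\vartheta_2,\qquad \mathscr L\vartheta_2=2\ii A\,\partial_y^2k\;\vartheta_1,\qquad \partial_y\vartheta_1(0,t)=\vartheta_2(0,t)=0 .
\end{equation}
Given a solution of \eqref{sys}, put $n:=\int_0^y\vartheta_1$ and $u:=\vartheta_2+\ii A\,n\,\partial_yk$. Then $u=\partial_y\mathscr Ln$, and both $u$ and $\mathscr Ln$ vanish at $y=0$. Since $\partial_yk$ solves the heat equation, we have $\mathscr L(n\,\partial_yk)=\partial_yk\,\mathscr Ln-2\vartheta_1\partial_y^2k$. Hence $\mathscr Lu=\ii A\,\partial_yk\,\mathscr Ln$, that is, $u$ solves \eqref{Pr}.

With $\eta=y/\sqrt t$, we seek $\vartheta_1=t^\lambda e^{-\eta^2/8}f_1$ and $\vartheta_2=A^{1/2}t^{\lambda-1}e^{-\eta^2/8}f_2$, where $f_1,f_2$ depend on $\eta$ only. The function $F$ attains its maximum only at $\eta_0=\sqrt2$, and $\gamma:=-F''(\eta_0)/2>0$. Put
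\[
\beta:=A^{-1/4},\qquad \eta=\eta_0+\beta\xi,\qquad \lambda=-\ii AF(\eta_0)+A^{1/2}\nu .
\]
Then \eqref{sys} turns into
\begin{equation}\label{sys2}
(\nu+T^N_\beta)f_1=f_2,\qquad (\nu-\beta^2+T^D_\beta)f_2=2\ii F''(\eta)f_1,
\end{equation}
where $T_\beta^N$ and $T_\beta^D$ are the Neumann and Dirichlet realizations, on $\xi>-\eta_0/\beta$, of
\[
T_\beta:=-\partial_\xi^2+\beta^2\Big(\frac{\eta^2}{16}+\frac14\Big)-\ii\beta^{-2}\big(F(\eta_0)-F(\eta)\big).
\]
Their formal limit is the complex harmonic oscillator $T_0=-\partial_\xi^2-\ii\gamma\xi^2$ on $\R$. Its spectrum consists of the eigenvalues $(2j+1)\nu_0$, $j\ge0$, with $\nu_0:=\sqrt\gamma\,e^{-\ii\pi/4}$.

We have $F(\eta_0)-F(\eta)\ge c\min\{(\eta-\eta_0)^2,1\}$. Therefore, for $\nu$ near $\nu_0$ and either boundary condition,
\[
\Re\Big(e^{\ii\pi/4}\int\bar f\,(\nu+T_\beta)f\,d\xi\Big)\ge c\int\Big(|\partial_\xi f|^2+\big(1+\min\{\xi^2,\beta^{-2}\}\big)|f|^2\Big)d\xi .
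\]
Extend all functions by zero to $\R$. If $\beta\to0$, $\nu_\beta\to\nu$ and $g_\beta\rightharpoonup g$ in $L^2(\R)$, this inequality makes $(\nu_\beta+T_\beta)^{-1}g_\beta$ precompact in $L^2(\R)$, and its only possible limit is $(\nu+T_0)^{-1}g$. Thus the resolvents converge in norm, uniformly near $\nu_0$. Since $2\ii F''(\eta_0)=4\nu_0^2$, the same reasoning shows that the compact operators
\[
\mathscr K_\beta(\nu):=(\nu+T_\beta^N)^{-1}(\nu-\beta^2+T^D_\beta)^{-1}\,2\ii F''
\]
converge in norm to $\mathscr K_0(\nu):=4\nu_0^2(\nu+T_0)^{-2}$, uniformly on a small closed disk centered at $\nu_0$. On this disk $I-\mathscr K_0(\nu)$ is invertible except at $\nu_0$, where it is not. Suppose that $I-\mathscr K_\beta(\nu)$ were invertible on the whole disk along a sequence $\beta\to0$. By the maximum principle its inverse would be bounded at $\nu_0$, uniformly in $\beta$, and $I-\mathscr K_0(\nu_0)$ would be invertible. So, for all large $A$, \eqref{sys2} has a nontrivial solution with $\Re\lambda\ge cA^{1/2}$.

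The corresponding $u$ has the form $t^{\lambda-1}u_*(\eta)$ with $u_*\in H^1_0(\R_+)$, whence $G(R)u_*=R^{\lambda-3/4}u_*$. It remains to check that $u_*\ne0$. Otherwise $\mathscr Ln=0$, and, writing $n=t^{\lambda+1/2}n_*(\eta)$, we get
\[
(\lambda+\tfrac12+\ii AF)\,n_*=\partial_\eta^2n_*+\tfrac12\eta\,\partial_\eta n_*,\qquad n_*(0)=0 .
\]
The right-hand side is in $X$, and so $n_*\in X$. Multiplying by $\bar n_*$, integrating and taking real parts gives $n_*=0$. Then $f_1=f_2=0$, a contradiction.\QED

From now on $A$ is fixed as in Lemma \ref{L31}. The operator $b(k(t))$ is compact from $H^1(\R_+)$ to $X$. By Duhamel's formula, $G(R)$ is then a compact perturbation of the contraction obtained for $A=0$. The spectral theory of quasi-compact semigroups \cite[Theorem V.3.1]{EN} thus applies to $e^{-s/2}G(e^s)$, and gives the following. The generator of $G(e^s)$ has finitely many eigenvalues, of finite multiplicity, with largest real part $\sigma_*>1$. If $\Pi$ is their spectral projection, there is $\delta\in(0,1/16)$ such that, for all $R\ge1$ and $u\in X$,
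\begin{equation}\label{dich}
\begin{gathered}
\|G(R)\|\le CR^{\sigma_*+\delta/2},\qquad \|G(R)(I-\Pi)\|\le CR^{\sigma_*-2\delta},\\
\|G(R)\Pi u\|_X\ge cR^{\sigma_*-\delta/2}\|\Pi u\|_X .
\end{gathered}
\end{equation}
We also fix $\sigma$ with $\Re\sigma=\sigma_*$ and a nonzero functional $\ell=\ell\,\Pi$ such that $\ell\,G(R)=R^\sigma\ell$.

We next ask whether a smooth pulse, acting on the uniform shear $u=y$, excites the fastest modes. Let $\varrho\in C_0^\infty(-1,1)$ be real, with $\int\varrho=1$, and let $U:=k*\varrho$. Then
\begin{equation}\label{Ubd}
|U|+y|\partial_yU|\le\frac{C}{2+t}\,e^{-cy^2/(2+t)}\quad(t\ge-1),\qquad \|U-k\|_*\le Ct^{-2}\quad(t\ge2).
\end{equation}
The solution of \eqref{Pr} that equals $y$ before the pulse is $y+\tilde u$, where
\begin{equation}\label{forced}
\partial_t\tilde u=\partial_y^2\tilde u+A\,b(U)\tilde u+A\,b(U)y,\qquad \tilde u(0,t)=0,\qquad \tilde u(\cdot,-1)=0 .
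\end{equation}

\begin{proposition}\label{P31}
The function $\varrho$ can be chosen so that, for all large $t$,
\[
\|\Pi\Lambda_t\tilde u(t)\|_X\ge c\,t^{\sigma_*},\qquad \|(I-\Pi)\Lambda_t\tilde u(t)\|_X\le C\,t^{\sigma_*-2\delta}.
\]
\end{proposition}
\Proof {\em Step 1.} For $t\ge2$ we regard $A\,b(U-k)\tilde u+A\,b(U)y$ as a source for $\mathscr P$. By \eqref{Ubd}, its norm is at most $C(t^{-2}\|\tilde u\|_X+t^{-1/4})$. Duhamel's formula, \eqref{dich} and Gronwall's lemma give first $\|\tilde u(t)\|_X\le Ct^{\sigma_*+\delta/2}$, and then the second inequality of the statement. They also show that
\[
\Gamma(\varrho):=\lim_{t\to\infty}t^{-\sigma}\ell\big(\Lambda_t\tilde u(t)\big)
\]
exists. It is therefore enough to find $\varrho$ with $\Gamma(\varrho)\neq0$. We shall do so by letting a small, rapid precursor precede a given pulse.

\smallskip
{\em Step 2.} Fix $\varrho_0\in C_0^\infty(0,1)$ with integral one. Consider the differential equation in \eqref{forced} for $t\ge0$ only, with datum $\tilde u(\cdot,0)=u_0\in X$ and with $U=k*\varrho_0+U_1$. Here $U_1$ may be complex, and
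\[
[U_1]:=\sup_{t\ge0}\big((1+t)^2\|U_1(t)\|_*+\|b(U_1(t))y\|_X\big)<\infty .
\]
The estimates of Step 1 are uniform on bounded sets of $(U_1,u_0)$. Hence the above limit has the form
\begin{equation}\label{aff}
\Gamma_0(U_1)+\Gamma_1(U_1)u_0 ,
\end{equation}
where the number $\Gamma_0$ and the functional $\Gamma_1$ are holomorphic in $U_1$ and bounded on bounded sets. Write $\Gamma_1(0)u_0=\int Z_0u_0\,dy$, with $Z_0\in X$.

We claim that $Z_0\ne0$. For data given at a late time $s$ instead of $0$, the analogous functional is $s^{-\sigma}(\ell\Lambda_s+O(1/s))$, which is not zero. Moreover, the evolution operator from $0$ to $s$ has dense range, by backward uniqueness for the adjoint equation. The claim follows.

For $t<0$, let $Z(t)$ be the solution at time $|t|$ of the Dirichlet heat equation with datum $Z_0$. Then $\partial_yZ(0,t)=\int k(y,|t|)Z_0(y)\,dy$. This function is analytic in $t$ and, up to a factor, is a Laplace transform in the variable $y^2$. We may thus choose $t_0\in(-1,0)$ with $\partial_yZ(0,t_0)\ne0$.

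\smallskip
{\em Step 3.} Take a real $\psi\in C_0^\infty(0,1)$, $\psi\not\equiv0$, with $\int\psi\,dt=\int t\psi\,dt=0$. Then $\Psi:=k*\psi$ satisfies
\begin{equation}\label{Psi}
|\partial_y^j\Psi|\le C_j(1+t)^{-3-j/2}e^{-cy^2/(1+t)},\qquad t\ge0 .
\end{equation}
Put $U^\flat:=\partial_t\Psi=\partial_y^2\Psi$ and
\[
m:=\tfrac38\,y\,\Psi-\tfrac38\,y^2\partial_y\Psi+\tfrac1{12}\,y^3\partial_y^2\Psi .
\]
Direct differentiation gives $(\partial_t-\partial_y^2)m=yU^\flat-\frac12y^2\partial_yU^\flat$. For small $\kappa>0$ and real $\beta$, define
\[
\varrho(t):=\varrho_0(t)+\beta\,\frac{d\psi}{dt}\Big(\frac{t-t_0}{\kappa^2}\Big),\qquad U_\kappa(y,t):=U^\flat\Big(\frac y\kappa,\frac{t-t_0}{\kappa^2}\Big),
\]
so that $\int\varrho=1$ and $k*\varrho=k*\varrho_0+\beta U_\kappa$. For $t\le0$ only the second term is present, and there $\tilde u=\beta u_1+\beta^2u_2+\cdots$, with
\[
u_1=-\ii A\kappa^3\,m\Big(\frac y\kappa,\frac{t-t_0}{\kappa^2}\Big),\qquad (\partial_t-\partial_y^2)u_2=A\,b(U_\kappa)u_1 .
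\]
By \eqref{Psi}, $[U_\kappa]=O(\kappa^8)$ and $\|u_1(\cdot,0)\|_X=O(1)$. In view of \eqref{aff}, the coefficient of $\beta^2$ in the entire function $\beta\mapsto\Gamma(\varrho)$ is
\[
\int_0^\infty Z_0\,u_2(\cdot,0)\,dy+O(\kappa^8)=A\int_{t_0}^0\!\int_0^\infty Z\;b(U_\kappa)u_1\,dy\,dt+O(\kappa^8).
\]
The interval $(t_0/2,0)$ contributes $O(\kappa^8)$, while $|Z|\le Cy$ on $(t_0,t_0/2)$. After rescaling, dominated convergence shows that the coefficient equals
\begin{equation}\label{coef}
-A^2\,\partial_yZ(0,t_0)\,\mathcal I\,\kappa^7+o(\kappa^7),\qquad \mathcal I:=\iint y\Big(U^\flat m-\partial_yU^\flat\int_0^ym\Big)dy\,dt .
\end{equation}

To evaluate $\mathcal I$ we take Fourier transforms in $t$. With $q=\sqrt{\ii\omega}$, $\Re q>0$, we have $\widehat\Psi=\widehat\psi\,e^{-qy}$. Plancherel's theorem and two integrations by parts in $y$ give $\mathcal I=\frac1{2\pi}\int|\widehat\psi|^2j(\omega)\,d\omega$, where
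\[
j(\omega)=\bar q^{\,2}\int_0^\infty\Big(2y+\frac1{\bar q}\Big)\Big(\frac{3y}8+\frac{3qy^2}8+\frac{q^2y^3}{12}\Big)e^{-(q+\bar q)y}\,dy .
\]
The function $j$ is positively homogeneous of degree $-1/2$, and $j(-\omega)=\overline{j(\omega)}$. At $\omega=2$ we have $q=1+\ii$, and
\[
j(2)=-2\ii\Big(\frac{15+17\ii}{32}+\frac{1+11\ii}{64}\Big)=\frac{45-31\ii}{32}.
\]
Hence $\mathcal I>0$. For small $\kappa$ the coefficient \eqref{coef} is not zero, and so $\Gamma(\varrho)\ne0$ for some real $\beta$.\QED

\begin{remark}\label{R31}{\rm
We fix such a $\varrho$ once and for all. Neither $A$ nor $\varrho$ depends on any datum of the pipe problem. Changing $A$ into $-A$ amounts to complex conjugation in \eqref{Pr}. All results of this section thus hold for $-A$ too, with the same $\varrho$, $\sigma_*$ and $\delta$.}
\end{remark}

\section{Unstable Pulsatile Flows}
Let $\Phi$ and $T$ be given, and put $t_1:=T/8$. For $0<\tau<t_1/2$ we set
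\[
\varrho_\tau(t):=\tau^{-1}\varrho(t/\tau),\qquad k_\tau:=k*\varrho_\tau,\qquad \hat t:=\max\{t,\tau\}.
\]
Our first task is to construct a pulse in the pipe that starts like $k_\tau$, and leaves no trace after a finite time.

\begin{lemma}\label{L41}
There is a real radial solution $W_\tau\in C^\infty(\overline\Sigma\times\R)$ of the heat equation, vanishing for $t\le-\tau$ and for $t\ge3t_1$, with the following properties.
\begin{itemize}
\item[{\rm(a)}] For $-\tau\le t\le t_1/2$ we have $W_\tau=\zeta(y)k_\tau(y,t)+E_\tau$, where $\zeta$ is a fixed smooth function with $\zeta(0)=1$, and $\|E_\tau(t)\|_*\le C\hat t^{-1/8}$.
\item[{\rm(b)}] As $\tau\to0$, $W_\tau$ converges in $C^\infty(\overline\Sigma\times[s,\infty))$ for every $s>0$.
\item[{\rm(c)}] $\displaystyle\int_\R\int_\Sigma|W_\tau(r,t)-W_\tau(1,t)|\le C_T$, where $C_T$ depends only on $T$.
\end{itemize}
\end{lemma}
\Proof Let $\zeta$ be smooth, equal to $r^{-1/2}$ for $r\ge1/2$ and to $0$ for $r\le1/4$. The function $f:=(\Delta-\partial_t)(\zeta k)$ equals $\frac14r^{-5/2}k$ for $r\ge1/2$ and is bounded elsewhere. Hence, for $0<t\le t_1$,
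\[
\|f\|_{L^4(\Sigma)}\le Ct^{-7/8},\qquad \|yf\|_{L^\infty}\le Ct^{-1/2}.
\]
Put $E(t):=\int_0^te^{(t-s)\Delta}f(s)\,ds$, with the Dirichlet Laplacian of $\Sigma$. The usual smoothing estimates give $|E|\le Ct^{-1/8}$ and $|\nabla E|\le Ct^{-5/8}$. The function $(1-r^2)E$ then solves the heat equation with a source bounded by $Ct^{-5/8}$, and so its gradient is bounded by $Ct^{-1/8}$. Thus $\|E(t)\|_*\le Ct^{-1/8}$.

For $t>0$, $K:=\zeta k+E$ solves the heat equation with zero boundary values. Its expansion in Bessel functions shows that $K(0,t)$, its value on the axis, is analytic for $t>0$, and that
\[
K(r,t)=\sum_{j\ge0}\frac{r^{2j}}{4^j(j!)^2}\,\frac{d^j}{dt^j}K(0,t).
\]
As in \cite{LMR}, we replace $K(0,t)$ in this series by $\chi(t)K(0,t)$. Here $\chi$ is of Gevrey class $3/2$, equals $1$ for $t\le t_1$, and vanishes for $t\ge2t_1$. The new series converges with all its derivatives. Its sum $W$ solves the heat equation for $t>0$, equals $K$ for $t\le t_1$, and vanishes for $t\ge2t_1$.

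Set $W:=0$ for $t\le0$, and $W_\tau:=W*\varrho_\tau$ for $r<1$. For $t<t_1-\tau$ this is the solution of the heat equation that starts from rest and has boundary value $\varrho_\tau$. For $t>\tau$ it is an average of translates of the smooth function $W$. It is therefore smooth up to the boundary, and (a) and (b) hold. Finally, $W$ is integrable on $\Sigma\times\R$, and $W_\tau(1,\cdot)=\varrho_\tau+W(1,\cdot)*\varrho_\tau$ with $W(1,\cdot)\in C_0^\infty(\R)$. This gives (c).\QED

We shall add to $V_\Phi$ the profile $\pm(A/\alpha)\big(W_\tau(r,t)-W_\tau(1,t)\big)$. Its second term depends only on time, and merely multiplies the solutions of \eqref{LNS} by a factor of modulus one. We are thus led to the equation
\begin{equation}\label{pipe}
\partial_tw=Lw\pm A\,B(W_\tau)w+f\qquad\text{in }H_\alpha ,
\end{equation}
and denote by $S^\pm_\tau(t,s)$ its evolution operator for $f=0$. Up to Proposition \ref{P41} included, $\alpha$ is fixed and constants may depend on it. We give the arguments for the upper sign; by Remark \ref{R31}, all constants can be chosen to serve both.

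From \eqref{Ubd} we have
\begin{equation}\label{ktau}
|k_\tau|+y|\partial_yk_\tau|\le C\hat t^{-1}e^{-cy^2/\hat t},
\end{equation}
and hence $\|B(W_\tau(t))\|\le C/\hat t$ for $t\le t_1/2$. To compare \eqref{pipe} with \eqref{Pr}, we regard $\sqrt r\,v_z$ as a function of $y$, extend it by zero to $y>1$, and set
\[
J_tv:=\Lambda_t\big(\sqrt r\,v_z\big)\in X .
\]
Clearly $\|J_tv\|_X\le\|v\|$ and $J_{Rt}=\Lambda_RJ_t$.

\begin{lemma}\label{L42}
Let $\epsilon_n\to0$, and suppose that one of the following holds:
\[
{\rm(i)}\ \ \tau_n=\epsilon_n,\ \ s_0=-1,\ \ U=k*\varrho;\qquad\quad{\rm(ii)}\ \ \tau_n/\epsilon_n\to0,\ \ s_0=1,\ \ U=k .
\]
On a bounded interval $[s_0,s_1]$ let $w_n(s)$ solve
\[
\partial_sw_n=\epsilon_n\big[L+A\,B(W_{\tau_n}(\epsilon_ns))\big]w_n+{\rm P}f_n .
\]
Assume that $\|w_n(s_0)\|$ is bounded and $J_{\epsilon_n}w_n(s_0)\rightharpoonup u_0$. Assume also that, uniformly in $s$, the radial component of $f_n$ tends to zero in $\|\cdot\|$ and $J_{\epsilon_n}f_n\to f$ in $X$. Let $u$ solve \eqref{Pr} with the source $f$ added and with $u(s_0)=u_0$. Then $J_{\epsilon_n}w_n(s_1)\rightharpoonup u(s_1)$, and
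\[
\limsup_{n\to\infty}\big(\|w_n(s_1)\|^2-\|w_n(s_0)\|^2\big)\le\|u(s_1)\|_X^2-\|u_0\|_X^2 .
\]
\end{lemma}
\Proof Put $U_n(s):=\epsilon_nW_{\tau_n}(\epsilon_ns)$. Lemma \ref{L41}(a), \eqref{Ubd} and \eqref{ktau} give
\begin{equation}\label{conv}
\big\|U_n(s)-U(y/\sqrt{\epsilon_n},s)\big\|_*\to0\quad\text{uniformly in }s .
\end{equation}
The energy equation is
\begin{equation}\label{en}
\frac12\frac d{ds}\|w_n\|^2+\epsilon_na(w_n,w_n)=\Re\big\langle-\ii A\,U_n'\varphi_{w_n}e_z+f_n,\;w_n\big\rangle+O(\epsilon_n)\|w_n\|^2 .
\end{equation}
By \eqref{Hardy}, it bounds $\sup_s\|w_n\|$ and $\epsilon_n\int a(w_n,w_n)\,ds$. So $u_n:=J_{\epsilon_n}w_n$ vanishes at $\eta=0$, and is bounded in $L^\infty_sX$ and in $L^2_sH^1(0,M)$ for each $M$.

Given $\phi\in C_0^\infty(\R_+)$, define $\xi_n\in\mathcal D_\alpha$ through its axial component
\[
r^{-1/2}\epsilon_n^{-1/4}\phi(y/\sqrt{\epsilon_n})-c_n\chi_0(r).
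\]
Here $\chi_0\in C_0^\infty(0,1)$ is fixed, with $\int\chi_0\,r\,dr=1$, and $c_n=O(\epsilon_n^{1/4})$ makes the flux vanish. Let $\xi_n^0$ be the sum of $-c_n\chi_0e_z$ and of the radial part of $\xi_n$. Then $\|\xi_n^0\|=O(\epsilon_n^{1/4})$ and $a(\xi^0_n,\xi^0_n)=O(1)$, while $\epsilon_na(\xi_n,\xi_n)=O(1)$. Consequently $\langle w_n,\xi_n\rangle=\int u_n\bar\phi\,d\eta+o(1)$, and the $s$-derivative of the left-hand side is bounded in $L^2(s_0,s_1)$. Along a subsequence, $u_n(s)$ therefore converges weakly for every $s$. By the $H^1$ bound, $u_n$ also converges strongly in $L^2_sL^2(0,M)$ for every $M$.

Now test the equation with $\xi_n$. The terms containing $\xi_n^0$ tend to zero, and by \eqref{conv} the others converge to the weak form of the equation for $u$. The limit of $u_n$ lies in $L^2_sH^1_0(\R_+)$, by lower semicontinuity. It is thus equal to $u$, and the whole sequence converges.

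Lastly, we integrate \eqref{en} in $s$. In the term containing $U_n'$, the region $y<M\sqrt{\epsilon_n}$ passes to the limit by strong convergence. By \eqref{Hardy} and \eqref{conv}, the rest is at most $C\sup_{\eta>M}\eta|\partial_\eta U|+o(1)$, which is small for large $M$. The term with $f_n$ converges, and the dissipation is lower semicontinuous. Comparison with the energy equality for $u$ concludes the proof.\QED

Next we show that, as long as $\tau\ll t\ll1$, the evolution preserves and expands the cones
\[
\mathcal C_t:=\big\{v\in H_\alpha:\ \|v\|\le2\|\Pi J_tv\|_X\big\}.
\]

\begin{lemma}\label{L43}
There are $R>1$, $N_0>1$ and $t_*\in(0,t_1/(2R))$ such that the following holds whenever $N_0\tau\le t\le t_*$.
\begin{itemize}
\item[{\rm(a)}] $\|S_\tau(Rt,t)\|\le R^{\sigma_*+\delta}$.
\item[{\rm(b)}] Let $w$ solve \eqref{pipe} on $[t,Rt]$, with $w(t)\in\mathcal C_t$ and $N_0\,t\sup\|f\|\le\|w(t)\|$. Then $w(Rt)\in\mathcal C_{Rt}$ and $\|w(Rt)\|\ge R^{\sigma_*-\delta}\|w(t)\|$.
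\end{itemize}
\end{lemma}
\Proof By \eqref{dich} we can fix $R$ so large that $\|G(R)\|+1<R^{\sigma_*+\delta}$, and that
\begin{equation}\label{Rch}
\|G(R)u_0\|_X+1<2\|G(R)\Pi u_0\|_X,\qquad \|G(R)\Pi u_0\|_X>\|\Pi\|\,R^{\sigma_*-\delta}
\end{equation}
whenever $\|u_0\|_X\le1$ and $\|\Pi u_0\|_X\ge1/2$. Suppose that no $N_0$ and $t_*$ will do. Then there are solutions $w_n$ that violate (a) or (b) at times $t=\epsilon_n\to0$, with
\[
\tau_n/\epsilon_n\to0,\qquad \|w_n(\epsilon_n)\|=1,\qquad \epsilon_n\sup\|f_n\|\to0 .
\]
We may assume that $J_{\epsilon_n}w_n(\epsilon_n)\rightharpoonup u_0$, with $\|u_0\|_X\le1$. Since $\Pi$ has finite rank, Lemma \ref{L42}(ii) yields
\[
\Pi J_{R\epsilon_n}w_n(R\epsilon_n)\to G(R)\Pi u_0,\qquad \limsup\|w_n(R\epsilon_n)\|\le\|G(R)u_0\|_X+1 .
\]
So (a) is not violated for large $n$. In case (b) we also have $\|\Pi u_0\|_X\ge1/2$, and \eqref{Rch} shows that (b) is not violated either.\QED

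These lemmas identify the effect of a short pulse on an arbitrary smooth disturbance.

\begin{proposition}\label{P41}
There are a sequence $\tau\to0$, numbers $m_\tau^\pm\to\infty$, and nonzero $Y^\pm\in H_\alpha$ such that, for every $t>3t_1$,
\[
\frac1{m^\pm_\tau}\,S^\pm_\tau(t-\tau,-\tau)\longrightarrow\sh(\,\cdot\,)\;e^{(t-3t_1)L}\,Y^\pm
\]
in the norm of bounded operators on $\mathcal D_\alpha$.
\end{proposition}
\Proof For $v\in\mathcal D_\alpha$, the difference $w(t):=S_\tau(t,-\tau)v-v$ solves \eqref{pipe} with $w(-\tau)=0$ and $f=Lv+AB(W_\tau)v$. By Sobolev embedding,
\[
|v_z-\sh(v)y|\le Cy^{3/2}\|v\|_{\mathcal D_\alpha},\qquad |\varphi_v-\tfrac12\sh(v)y^2|\le Cy^{5/2}\|v\|_{\mathcal D_\alpha}.
\]
Lemma \ref{L41}(a) and \eqref{ktau} then give, for $t\le t_1/2$,
\begin{equation}\label{seed}
\begin{gathered}
\big\|f-A\,\sh(v)\,{\rm P}\big[(b(k_\tau)y)\,e_z\big]\big\|\le C\hat t^{-1/8}\|v\|_{\mathcal D_\alpha},\\
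\|f\|\le C\hat t^{-1/4}\|v\|_{\mathcal D_\alpha}.
\end{gathered}
\end{equation}

Fix $v^\sharp\in\mathcal D_\alpha$ with $\sh(v^\sharp)=1$, and let $w^\sharp$ be the corresponding $w$. By \eqref{seed}, Lemma \ref{L42}(i) applies to $\tau^{-3/4}w^\sharp(\tau s)$, and the limit is the solution $\tilde u$ of \eqref{forced}. Thus, for each $N>1$, as $\tau\to0$,
\[
\tau^{-3/4}\,\Pi J_{N\tau}w^\sharp(N\tau)\to\Pi\Lambda_N\tilde u(N),\qquad \limsup\tau^{-3/4}\|w^\sharp(N\tau)\|\le\|\tilde u(N)\|_X .
\]
Let $C^\sharp:=C\|v^\sharp\|_{\mathcal D_\alpha}$, with $C$ as in \eqref{seed}. By Proposition \ref{P31}, and since $\sigma_*>1$, we can fix $N\ge N_0$ so large that the two conditions
\begin{equation}\label{ind}
w^\sharp(t)\in\mathcal C_t,\qquad \|w^\sharp(t)\|\ge N_0\,C^\sharp\,t^{3/4}
\end{equation}
hold at $t=N\tau$ for all small $\tau$. We now restrict $\tau$ to the sequence $t_*/(NR^j)$, $j\in\mathbb N$. As $\sigma_*-\delta>3/4$, Lemma \ref{L43}(b) propagates \eqref{ind} through the times $N\tau,\,RN\tau,\dots,t_*$, and gives
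\begin{equation}\label{low}
w^\sharp(t_*)\in\mathcal C_{t_*},\qquad m_\tau:=\|w^\sharp(t_*)\|\ge c\,\tau^{3/4-\sigma_*+\delta}\to\infty .
\end{equation}

Suppose next that $\sh(v)=0$ and $\|v\|_{\mathcal D_\alpha}\le1$. Then $\|f\|\le C\hat t^{-1/8}$. The energy estimate gives $\|w(N\tau)\|\le C\tau^{7/8}$. Together with Lemma \ref{L43}(a), it also gives $\|w(Rt)\|\le R^{\sigma_*+\delta}\|w(t)\|+Ct^{7/8}$ for $N\tau\le t\le t_*$. Iterating, and recalling that $\delta<1/16$, we obtain
\begin{equation}\label{up}
\|w(t_*)\|\le C\tau^{7/8-\sigma_*-\delta}=o(m_\tau).
\end{equation}

Along a subsequence, $w^\sharp(t_*)/m_\tau$ converges weakly to some $Y_*$. By \eqref{low}, $\|\Pi J_{t_*}Y_*\|_X\ge1/2$, so that $Y_*\ne0$. By Lemma \ref{L41}(b), $S_\tau(3t_1,t_*)$ converges in norm to an evolution operator $S_0$, and $Y:=S_0Y_*\ne0$ by backward uniqueness. For small $\tau$ we have $S_\tau(t-\tau,3t_1)=e^{(t-\tau-3t_1)L}$, and this converges in norm to a compact operator from $H_\alpha$ to $\mathcal D_\alpha$. The statement follows on writing $v=\sh(v)v^\sharp+(v-\sh(v)v^\sharp)$ and using \eqref{up}.\QED

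To close the cycle, the amplified disturbance must be felt by the next pulse.

\begin{lemma}\label{L44}
There is $\alpha_0=\alpha_0(\Phi)$ such that, if $\alpha\ge\alpha_0$ and $Y\in H_\alpha\setminus\{0\}$, the zeros of $t\mapsto\sh(e^{tL}Y)$ in $(0,\infty)$ are isolated.
\end{lemma}
\Proof In this proof constants depend only on $\Phi$. The function in question is analytic; suppose that it vanishes identically. Let $v:=e^{tL}Y$ and $\Omega:=(\ii\alpha v_r-v_z')/r$. Since $V_\Phi'/r$ is constant, the vorticity equation is
\[
\partial_t\Omega+\alpha^2\Omega=\mathscr T\Omega,\qquad \mathscr T:=\Delta_4-\ii\alpha V_\Phi,\qquad \Delta_4:=\partial_r^2+\frac3r\,\partial_r .
\]
Our assumption means that $\Omega(1,t)=0$. Accordingly, we consider $\mathscr T$ in $L^2(r^3dr)$ with the Dirichlet condition. Let $H:=I_1(\alpha r)/r$, with $I_1$ the modified Bessel function, so that $\Delta_4H=\alpha^2H$. As $v$ is solenoidal and vanishes at the wall, integration by parts shows that $\Omega(t)$ is orthogonal to $H$ in $L^2(r^3dr)$ for all $t>0$.

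We claim that, for large $\alpha$, no eigenfunction $f$ of $\mathscr T$ is orthogonal to $H$. Its eigenvalue $\lambda$ satisfies $\Re\lambda\le0$ and $|\Im\lambda|\le C\alpha$. Put $\mathcal E:=|f'|^2+(\alpha-\Re\lambda)|f|^2$. The equation for $f$ gives $(r^6\mathcal E)'\ge-C\sqrt\alpha\,r^6\mathcal E$, whence
\[
r^3|f(r)|\le\alpha^{-1/2}e^{C\sqrt\alpha\,y}\,|f'(1)| .
\]
Moreover, $H(r)\le CH(1)e^{-\alpha y/2}$, because $I_1(x)/x$ is comparable to $e^x(1+x)^{-3/2}$. If $f$ is orthogonal to $H$, Green's formula yields
\[
H(1)|f'(1)|=\alpha\,\Big|\int_0^1V_\Phi fH\,r^3dr\Big|\le C\alpha^{-1/2}H(1)|f'(1)| .
\]
For large $\alpha$ this forces $f'(1)=0$, and so $f=0$, as claimed.

Let $\Omega_1$ be the value of $\Omega$ at $t=1$. Taking Laplace transforms, we see that the meromorphic function $(\lambda-\mathscr T)^{-1}\Omega_1$ is orthogonal to $H$. At a pole, its leading Laurent coefficient would be an eigenfunction orthogonal to $H$. It is therefore entire. Now $\mathscr T$ is a bounded perturbation of $\Delta_4$, whose consecutive eigenvalues have gaps tending to infinity. So the resolvent tends to zero on a sequence of expanding circles, and $\Omega_1=0$ by the maximum principle. It follows that $e^LY=0$, and then $Y=0$.\QED

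Our main result can now be stated and proved.

\begin{theorem}\label{T1}
Let $\Phi\in\R$, $T>0$ and $\varepsilon>0$. For every sufficiently large $\alpha$ and every $\mu_0>1$, there is a smooth $T$-periodic function $h$ with
\[
\int_0^Th\,dt=0,\qquad\int_0^T|h|\,dt<\varepsilon,
\]
such that the Womersley flow $V_{\Phi+h}$ has a Floquet multiplier $\mu$ with $|\mu|>\mu_0$. The corresponding disturbance is axisymmetric, without swirl, and has wave number $\alpha$.
\end{theorem}
\Proof Let $\alpha\ge\max\{1,\alpha_0\}$ be such that $2AC_T/\alpha<\varepsilon$. Take $Y^\pm$ from Proposition \ref{P41}, and put $Y^\pm(t):=e^{(t-3t_1)L}Y^\pm$. Since $6t_1<T$, Lemma \ref{L44} allows us to write $T=T_++T_-$ with
\[
T_\pm>3t_1,\qquad \sh\big(Y^\pm(T_\pm)\big)\ne0 .
\]
Set $\widetilde W_\tau(r,t):=W_\tau(r,t)-W_\tau(1,t)$ and
\[
V(r,t):=V_\Phi(r)+\frac A\alpha\sum_{n\in\mathbb Z}\Big[\widetilde W_\tau(r,t-nT)-\widetilde W_\tau(r,t-nT-T_+)\Big].
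\]
The function $V$ is smooth and $T$-periodic, it vanishes at the wall, and $\partial_tV-\Delta V$ depends only on $t$. It is thus the Womersley flow for its own flow rate $\Phi+h$. The two pulses have opposite signs, so that $h$ has mean zero. By Lemma \ref{L41}(c), $\int_0^T|h|\,dt\le2AC_T/\alpha<\varepsilon$, whatever $\tau$ is.

For small $\tau$ the pulses do not overlap. Up to a factor of modulus one, the evolution operator of \eqref{LNS} from $-\tau$ to $T-\tau$ is then
\[
\mathscr M_\tau:=S_\tau^-(T_--\tau,-\tau)\,S_\tau^+(T_+-\tau,-\tau),
\]
which is compact on $\mathcal D_\alpha$. By Proposition \ref{P41}, $\mathscr M_\tau/(m_\tau^+m_\tau^-)$ converges in norm to the operator of rank one
\[
v\mapsto\sh(v)\,\sh\big(Y^+(T_+)\big)\,Y^-(T_-).
\]
The latter has the simple eigenvalue $\sh(Y^+(T_+))\,\sh(Y^-(T_-))\ne0$. Hence, for small $\tau$ in our sequence, $\mathscr M_\tau$ has an eigenvalue of modulus at least $c\,m_\tau^+m_\tau^-$, and this tends to infinity.\QED

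\section{Bifurcating Non-Parallel Solutions}
We turn to the nonlinear problem \eqref{NS}, with flow rate $\Phi+\theta h$ and $0\le\theta\le1$. We do not know whether the multipliers that leave the unit disk as $\theta$ increases are simple or non-resonant. We therefore rely on a topological invariant that is well known in the theory of Hopf bifurcation \cite{AY,IV}, and include the short proof of the property we need.

Let the circle act on $E=\bigoplus_{n=1}^{n_0}\mathbb C^{p_n}$, the angle $c$ acting on the $n$-th summand as $e^{\ii nc}$. A loop $\mathscr A$ of equivariant linear automorphisms of $E$ splits into complex linear blocks $\mathscr A_n$. We set $\iota(\mathscr A):=\sum_nw_n/n$, where $w_n$ is the winding number of $\det\mathscr A_n$.

\begin{lemma}\label{L51}
If two such loops are homotopic as loops of continuous equivariant maps from a sphere of $E$ centered at $0$ into $E\setminus\{0\}$, they have the same value of $\iota$.
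\end{lemma}
\Proof After composing with the inverse of one loop, we may assume that it is the identity. Use the other to glue two trivial bundles over disks into an equivariant vector bundle over $S^2$. Its $n$-th summand has Chern number $w_n$, for a suitable orientation. The homotopy provides an equivariant fiber map, of degree one on the fibers, from its sphere bundle to the trivial one. The two equivariant Euler classes therefore coincide in $H^*(S^2\times\mathbb{CP}^\infty)=\mathbb Z[e,x]/(e^2)$:
\[
\prod_{n:\,p_n>0}\big[(nx)^{p_n}+w_n\,e\,(nx)^{p_n-1}\big]=\prod_{n:\,p_n>0}(nx)^{p_n}.
\]
Comparing the coefficients of $e$ gives $\sum w_n/n=0$.\QED

\begin{theorem}\label{T2}
Let $\alpha$ and $h$ be as in Theorem {\rm\ref{T1}}, with $\alpha^2>\sup|V_\Phi'|$. There are numbers $\theta_j\to\theta_*\in(0,1)$ and $d_j\in\R$, and smooth axisymmetric solutions $U_j$ of \eqref{NS} with flow rate $\Phi+\theta_jh$, defined for all $t\in\R$, such that:
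\begin{itemize}
\item[{\rm(a)}] $U_j$ has period $2\pi/\alpha$ in $z$, and is not independent of $z$;
\item[{\rm(b)}] $U_j(r,z+d_j,t+T)=U_j(r,z,t)$, that is, $U_j$ is $T$-periodic in a frame that translates with speed $d_j/T$;
\item[{\rm(c)}] $U_j-V_{\Phi+\theta_jh}\,e_z\to0$ in $H^1$ of a period cell, uniformly in $t$.
\end{itemize}
\end{theorem}
\Proof Let $\mathcal H$ be the space of real, solenoidal, axisymmetric $H^1$ fields without swirl that have period $2\pi/\alpha$ in $z$, vanish at the wall and carry no flux. We give it the Dirichlet norm. The circle acts on $\mathcal H$ by the isometries $(\mathcal R_cv)(z):=v(z+c/\alpha)$.

Let $\mathcal F_\theta$ be the time-$T$ map of the nonlinear equations for the disturbance of $V_{\Phi+\theta h}$. By the standard theory of strong solutions \cite[Chapter 3]{He}, it is defined and smooth near $0\in\mathcal H$ for $\theta\in[0,1]$, and it commutes with $\mathcal R_c$. Its derivative $M_\theta$ at $0$ is compact, and extends to an entire function of $\theta$.

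On fields independent of $z$, both $\mathcal F_\theta$ and $M_\theta$ reduce to the Stokes semigroup, which has norm less than one. On fields with zero $z$-average, $M_\theta$ is the direct sum of operators $M_{\theta,n}$ that act on the wave numbers $n\alpha$, $n\ge1$. Since $\alpha^2>\sup|V'_\Phi|$, the energy equation shows that $M_0$ has spectral radius less than one.

If $\theta$ is real and $M_\theta$ has an eigenvalue $\mu$ with $|\mu|=1$, then $1=\mu\bar\mu$ is an eigenvalue of the compact operator $M_\theta\otimes M_\theta$. This is not the case at $\theta=0$. By the analytic Fredholm theorem, such $\theta$ are isolated. By Theorem \ref{T1}, we can then choose $\theta^*<1$ close to $1$ such that $M_{\theta^*}$ has no eigenvalue on the unit circle, while $M_{\theta^*,1}$ has one outside it.

We claim that the equation
\begin{equation}\label{fix}
v=\mathcal R_c\mathcal F_\theta(v),\qquad \theta\in[0,\theta^*],\quad c\in\R/2\pi\mathbb Z,
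\end{equation}
has nonzero solutions of arbitrarily small norm. Suppose not. Let $\mathsf Q$ be the projection onto the span $E$ of those Stokes eigenfunctions that have zero $z$-average and eigenvalue below some bound. If the bound is large, compactness gives $\|(I-\mathsf Q)M_\theta\|\le\rho<1$ for all $\theta\in[0,1]$. For small $v$, the contraction principle then determines $(I-\mathsf Q)v$ in terms of $x:=\mathsf Qv$. Equation \eqref{fix} reduces to $f_{\theta,c}(x)=0$, where $f_{\theta,c}$ is equivariant, is continuous in all its variables, and satisfies, uniformly,
\[
f_{\theta,c}(x)=\mathscr A_\theta(c)x+o(|x|).
\]
The $n$-th block of $\mathscr A_\theta(c)$ is the value at $\varsigma=e^{\ii nc}$ of the Schur complement of $I-\varsigma M_{\theta,n}$ with respect to $\mathsf Q$. This complement is holomorphic for $|\varsigma|\le1$, and is singular exactly when $1/\varsigma$ is an eigenvalue of $M_{\theta,n}$.

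For $\theta=0$ and $\theta=\theta^*$, the loop $\mathscr A_\theta$ thus consists of automorphisms. By the argument principle, $w_n/n$ is the number of zeros in $|\varsigma|<1$ of the determinant of the Schur complement. Hence $\iota(\mathscr A_0)=0$ and $\iota(\mathscr A_{\theta^*})\ge1$. By our assumption, however, $f_{\theta,c}$ has no zero on a small sphere, and so provides a homotopy between these two loops. This contradicts Lemma \ref{L51}, and proves the claim.

Let $(v_j,\theta_j,c_j)$ solve \eqref{fix}, with $0\ne v_j\to0$ and $\theta_j\to\theta_*$. Then $M_{\theta_*}$ has an eigenvalue on the unit circle, and so $0<\theta_*<\theta^*$. No $v_j$ is independent of $z$, because $\mathcal F_\theta$ is a strict contraction on such fields. By \eqref{fix}, the solution with initial disturbance $v_j$ extends to all times and satisfies (b) with $d_j=c_j/\alpha$. It is smooth by parabolic regularity, and (c) follows from continuous dependence on the data.\QED

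\begin{remark}{\rm
Since $\mathcal F_1$ is smooth and $M_1$ has spectral radius greater than one, the flow $V_{\Phi+h}$ is also nonlinearly unstable in $\mathcal H$; see \cite[Theorem 5.1.5]{He}.}
\end{remark}

\section{Further Properties: Stability in $L\log L$}
The amplification in Section 4 comes from the divergence of $\int dt/t$. We finally show that one logarithm is all that separates Theorem \ref{T1}, with $\Phi=0$, from stability. No symmetry of the disturbances is assumed here.

\begin{theorem}\label{T3}
There are absolute constants $\varepsilon_0,c_0>0$ with the following property. Let $g$ be smooth and $T$-periodic, with
\[
\frac1T\int_0^T|g|\log(e+|g|)\,dt\le\varepsilon_0 .
\]
Let $v$ solve \eqref{LNS} with $V=V_g$, and be either square integrable on $\Sigma\times\R$, or periodic in $z$ with zero flux. Then $\|v(t+T)\|_{L^2}\le e^{-c_0T}\|v(t)\|_{L^2}$.
\end{theorem}
\Proof The function $Q:=V'/r$ solves $\partial_tQ=\Delta_4Q$, the heat equation in the unit ball of $\R^4$. Moreover $g=-\pi\int_0^1Q\,r^3dr$, and so $Q'(1,t)=-\pi^{-1}dg/dt$. Let $\mathcal N(r,s)$ be the Neumann heat kernel of that ball, integrated over the boundary in its second variable. It vanishes at $s=0$ for $r<1$, and tends exponentially to $4$ as $s\to\infty$. Duhamel's formula and an integration by parts give
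\[
Q(r,t)=-\frac1\pi\int_0^\infty\partial_s\mathcal N(r,s)\,g(t-s)\,ds,\qquad r<1 .
\]
The Gaussian bounds for the time derivative of the heat kernel \cite[Chapter 6]{Ou} yield $|\partial_s\mathcal N|\le Cs^{-3/2}e^{-cy^2/s}$ for $s\le1$, while $|\partial_s\mathcal N|\le Ce^{-cs}$ for $s\ge1$. Thus $y|\partial_s\mathcal N|$ has a non-increasing majorant in $s$ whose integral is bounded independently of $y$. It follows that
\begin{equation}\label{max}
\sup_r\,y\,|Q(r,t)|\le C\,\mathcal Mg(t),
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator.

By Plancherel's theorem it is enough to consider a single mode, with axial wave number $\alpha\in\R$ and azimuthal wave number $l\in\mathbb Z$. If $v_\phi$ is its azimuthal component, we have
\[
rv_r=\ii\int_r^1(l\,v_\phi+\alpha s\,v_z)\,ds .
\]
Hardy's inequality gives $\|rv_r/y\|\le2(|l|+|\alpha|)\|v\|$. The production of energy is at most $\int_0^1|Q|\,|rv_r|\,|v_z|\,r\,dr$, and the dissipation is at least $c(1+l^2+\alpha^2)\|v\|^2$. With \eqref{max} we obtain
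\begin{equation}\label{last}
\frac d{dt}\|v\|\le\Big[C(|l|+|\alpha|)\,\mathcal Mg(t)-c\,(1+l^2+\alpha^2)\Big]\|v\| .
\end{equation}

The weak type $(1,1)$ inequality implies, for every $\kappa>0$,
\[
\frac1T\int_0^T\mathcal Mg\,dt\le\kappa+\frac CT\int_0^T|g|\log^+\frac{2|g|}\kappa\,dt ,
\]
with $C$ independent of $T$ by scaling; cf. \cite[Chapter I]{St}. Choosing first $\kappa$ and then $\varepsilon_0$, we make the left-hand side as small as we wish. The mean over a period of the bracket in \eqref{last} is then at most $-c/2$, for all $l$ and $\alpha$.\QED

\end{document}
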